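\documentclass[12pt,reqno]{amsart}

\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\T}{\mathbb{T}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\up}{\uparrow}
\newcommand{\dn}{\downarrow}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\dG}{d\Gamma}
\newcommand{\vphi}{\varphi}

\begin{document}

\title[Lower bounds for a repulsive Fermi gas]
{Lower bounds for the energy of a repulsive Fermi gas
and saturated ferromagnetism}
\author{Claude}
\date{Autonomous unpublished manuscript}

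\begin{abstract}
We prove a Li--Yau-type lower bound with a surface term for the
two-component Fermi gas with repulsion between opposite spins, in
every dimension $d\ge2$. At high density, and when Stoner's
criterion holds with a large constant, it shows that the ground
state is fully polarized and that a mixture of the two spins
separates into pure phases. Hard spheres are included.
\end{abstract}

\subjclass[2020]{81V74, 35P15, 82B10, 82D40.}

\keywords{Berezin--Li--Yau inequality, Fermi gas, Stoner
ferromagnetism, phase separation.}

\maketitle

\section{Introduction}\label{S:Intro}

The least kinetic energy of $N$ identical fermions in a domain
$\Omega\subset\R^d$ is the sum of the first $N$ Dirichlet
eigenvalues. By the Berezin--Li--Yau inequality
\cite{Berezin,Li-Yau} it is at least
\begin{equation}\label{LY}
K_d\,N^{1+2/d}|\Omega|^{-2/d},\qquad
K_d=\frac d{d+2}\,\frac{(2\pi)^2}{\omega_d^{2/d}},
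\end{equation}
where $\omega_d$ is the volume of the unit ball. A positive
correction to \eqref{LY} was found by Melas \cite{Melas}.
Ilyin \cite{Ilyin} sharpened it and carried it over to the Stokes
operator, for which the constraint $\operatorname{div}u=0$ lowers
the number of components entering the constant from $d$ to $d-1$.

For fermions with two spin states the constant in \eqref{LY}
becomes $2^{-2/d}K_d$. Stoner \cite{Stoner} predicted that a
repulsion whose mean energy per particle is large compared with the
Fermi energy makes the gas ferromagnetic. In its saturated form the
prediction says that the repulsion lowers the number of components
from two to one, so that the constant $K_d$ is restored exactly.

We study this question for the Hamiltonian
\begin{equation}\label{H}
H=-\sum_{i=1}^{N_\up}\Delta_{x_i}-\sum_{j=1}^{N_\dn}\Delta_{y_j}
+\sum_{i=1}^{N_\up}\sum_{j=1}^{N_\dn}V(x_i-y_j)
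\end{equation}
on the torus $\T=\R^d/L\Z^d$, $d\ge2$. The potential
$V:\T\to[0,\infty]$ is measurable, and for some $v>0$ and
$0<a\le L$
\begin{equation}\label{V}
V(x)\ge v\quad\text{for }|x|<a.
\end{equation}
A \emph{state} is a normalized function $\psi(X,Y)\in H^1(\T^N)$,
$N=N_\up+N_\dn$, that is antisymmetric in $X=(x_i)$ and in
$Y=(y_j)$. We write $\cE(\psi)\in[0,\infty]$ for the quadratic form
of $H$ and $E(N_\up,N_\dn)$ for its infimum over all states. A
fully polarized gas does not feel $V$, and its energy is
$$
E_0(N):=E(N,0)=\sum_{j=1}^N\mu_j,
$$
where $0=\mu_1\le\mu_2\le\dots$ are the eigenvalues of $-\Delta$
on $\T$.

With hard or soft spheres for $V$, \eqref{H} is a standard model of
itinerant ferromagnetism in atomic gases, see \cite{MZB}. Monte
Carlo computations for hard spheres in three dimensions
\cite{PBGT,CRT} indicate a fully polarized phase once the density
$\rho=N/L^d$ exceeds a constant multiple of $a^{-3}$. To our
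knowledge the existence of this phase has not been proved for any
$V$ and any $d\ge2$. The energy is rigorously known in the dilute
regime \cite{LSS}, where the gas is not ferromagnetic.

The rigorous results on ferromagnetism that we know of concern
lattices. They cover a single hole \cite{Nagaoka}, flat and nearly
flat bands (see \cite{Tasaki}), and special multi-band models
\cite{LLW,TT}. Closest to our work is the theorem of Freericks,
Lieb and Ueltschi \cite{FLU}, who deduced segregation in the
Falicov--Kimball model from a lattice Li--Yau bound with a boundary
term. In that model one species does not move. Their theorem was
applied to a very heavy second species in \cite{Ueltschi}, and to
the Hartree--Fock approximation of the Hubbard model in \cite{BLT}.

We prove that the fully polarized phase of \eqref{H} exists.

\begin{theorem}\label{T:main}
There are positive constants $C_d$ and $\kappa_d$, depending only
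on $d$, with the following property. Let $V$ satisfy \eqref{V} and
let $\rho=N/L^d$ satisfy
\begin{equation}\label{cond}
\rho a^d\ge C_d,\qquad v\rho a^d\ge C_d\,\rho^{2/d}.
\end{equation}
Then for $N_\up+N_\dn=N$ and $N_*=\min(N_\up,N_\dn)$
\begin{equation}\label{main}
E(N_\up,N_\dn)\ge E_0(N)+\kappa_d\,\rho^{2/d}
\min\bigl\{N_*,\ a\rho^{1/d}N_*^{1-1/d}\bigr\}.
\end{equation}
In particular, the $N$-particle ground states are exactly the fully
polarized free Fermi seas, and all states containing both spins lie
above them by a gap that is uniform in $L$.
\end{theorem}

The second condition in \eqref{cond} is Stoner's criterion with a
large constant. For hard spheres $v$ is arbitrary and only the
first condition remains. For $d\ge3$ and a fixed potential, however
weak, both conditions hold at all sufficiently high densities.

If $N_\up$ and $N_\dn$ are prescribed, the gas separates. Let
$M_R(X,Y)$ be the set of points of $\T$ that have particles of both
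spins within distance $R$, and let $\langle\,\cdot\,\rangle$ denote
the average with respect to $|\psi|^2dXdY$.

\begin{theorem}\label{T:sep}
Let $V$ be a fixed potential that satisfies \eqref{V} and vanishes
for $|x|\ge R_0$. Let $L\to\infty$ and
$N_\sigma/L^d\to\rho_\sigma>0$ for $\sigma=\up,\dn$, where
$\rho_\up+\rho_\dn$ satisfies \eqref{cond} with strict
inequalities. Then there is a constant $C$ such that for large $L$
\begin{equation}\label{surface}
C^{-1}L^{d-1}\le E(N_\up,N_\dn)-E_0(N)\le CL^{d-1},
\end{equation}
and hence
\begin{equation}\label{bulk}
\lim_{L\to\infty}L^{-d}E(N_\up,N_\dn)
=K_d(\rho_\up+\rho_\dn)^{1+2/d}.
\end{equation}
Moreover, every state with $\cE(\psi)\le E(N_\up,N_\dn)+1$
satisfies
\begin{equation}\label{mixed}
\langle|M_R|\rangle\le CR^dL^{d-1}\qquad\text{for all }R\ge a.
\end{equation}
\end{theorem}

The proof follows the scheme of \cite{Li-Yau,Melas,Ilyin}. The
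kinetic energy is the second moment of a momentum density $F$,
Bessel's inequality bounds $F$ from above, and a further term is
gained by showing that $F$ stays away from the extremal step
function. As in \cite{Ilyin}, we apply Bessel's inequality to
suborthonormal families. In \cite{Melas,Ilyin} the gain comes from
a bound on $\nabla F$. Here it comes from the regions that the
particles could occupy but leave almost empty.

More precisely, let $\mu=\mu_N$, and let $P$ be the pressure of the
polarized gas. If the $\dn$-particles are frozen, the
$\up$-particles are expelled from the places where the former are
dense. The Li--Yau argument then bounds the $\up$-part of $H-\mu N$
below by $-P$ times the remaining volume. Exchanging the spins and
adding, we get the desired value $-PL^d$, except that a region where
both species are sparse is counted twice. In \S\ref{S:Free} we show
that the remainder in Bessel's inequality returns three quarters of
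such a volume for each species.

The difficulty is that even the free Fermi sea contains empty
regions with positive probability, while \eqref{main} admits no
error proportional to $L^d$. We therefore count only those sparse
regions that are connected to a particle of the other spin. This
event can only be destroyed by adding a particle, and its
monotonicity confines all errors to the interface
(Lemmas~\ref{l:monotone} and~\ref{l:errors}).

The two species are combined in \S\ref{S:Two}, and the theorems are
proved in \S\ref{S:Proofs}. In \S\ref{S:Sharp} we show that for
$d=2,3$ and step potentials both conditions in \eqref{cond} are
necessary up to the value of the constant.

\begin{remark}
The remainder in the Berezin--Li--Yau argument is written out in
general form and used for one-particle problems in \cite{FLP}. The
energy needed to make a hole in the Fermi sea is estimated in
\cite{FLLS} in terms of the mean density. In our case the hole
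depends on the configuration of the particles.
\end{remark}

\begin{remark}
The Hamiltonian \eqref{H} is symmetric under the exchange of the
two spins, but not under all spin rotations. Our results do not
cover the Hubbard model, spin-independent potentials, or positive
temperature. We make no attempt to bring $C_d$ close to the
numerical threshold of \cite{PBGT,CRT}.
\end{remark}

\section{Estimates for antisymmetric functions}\label{S:Free}

In this section there is one species of particles. We fix
$\mu=k^2>0$ and divide $\T$ into a set $\cQ$ of half-open cubes of
side $\ell$, where $L/\ell$ is an integer. The letters $C$ and
$\kappa$ denote positive constants that depend only on $d$, and
$A\asymp B$ means $\kappa B\le A\le CB$.

Let $e_p=L^{-d/2}e^{ip\cdot x}$, $p\in(2\pi/L)\Z^d$, and let $\Pi_s$
be the orthogonal projection onto the span of the $e_p$ with
$|p|^2\le s$. We set
\begin{equation}\label{Pm}
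P=L^{-d}\sum_p(\mu-|p|^2)_+,\qquad m=P\ell^d/\mu.
\end{equation}
Since $P/k^{d+2}$ is a Riemann sum with mesh at most $2\pi/(k\ell)$,
\begin{equation}\label{Riemann}
P/k^{d+2}\to(2\pi)^{-d}\int_{\R^d}(1-|\xi|^2)_+\,d\xi
\quad\text{as }k\ell\to\infty,
\end{equation}
uniformly in $L\ge\ell$. Thus $m\asymp(k\ell)^d$ for large $k\ell$.

Let $\mathfrak h_N$ be the space of antisymmetric functions in
$L^2(\T^N)$. We denote by $c^*(f):\mathfrak h_N\to\mathfrak h_{N+1}$
the creation operator, which is linear in $f\in L^2(\T)$, and by
$c(f)$ its adjoint. They satisfy
\begin{equation}\label{CAR}
\|c(f)\psi\|^2+\|c^*(f)\psi\|^2=\|f\|^2\|\psi\|^2.
\end{equation}
For a bounded operator $B$ on $L^2(\T)$, $\dG(B)$ is the sum of $N$
copies of $B$, one for each variable. The map $B\mapsto\dG(B)$
preserves order, and
$(\dG(|f\rangle\langle f|)\psi,\psi)=\|c(f)\psi\|^2$.

For a measurable function $\chi$ with $0\le\chi\le1$ and for
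$\psi\in\mathfrak h_N$ we put
$$
F(p)=\|c(\chi e_p)\psi\|^2.
$$
If $\psi$ is the Slater determinant of an orthonormal family
$\{u_j\}$, then $F(p)=\sum_j|(\chi u_j,e_p)|^2$ is the function used
in \cite{Li-Yau,Melas,Ilyin}, and \eqref{CAR} is Bessel's inequality
together with its remainder.

\begin{lemma}\label{l:LY}
For every $\psi\in\mathfrak h_N$
\begin{equation}\label{LYrem}
\bigl(\dG(\chi(\mu+\Delta)_+\chi)\psi,\psi\bigr)
=P\|\chi\|^2\|\psi\|^2
-\int_0^\mu\sum_{|p|^2\le s}\|c^*(\chi e_p)\psi\|^2\,ds.
\end{equation}
If $k\ell$ is large, then also
\begin{equation}\label{number}
\bigl(\dG(\chi\Pi_{2\mu}\chi)\psi,\psi\bigr)
\le C_0\,m\,\ell^{-d}\|\chi\|^2\|\psi\|^2,\qquad C_0=C_0(d).
\end{equation}
\end{lemma}

\begin{proof}
The left-hand sides are $\sum_p(\mu-|p|^2)_+F(p)$ and
$\sum_{|p|^2\le2\mu}F(p)$. By \eqref{CAR},
$$
F(p)=L^{-d}\|\chi\|^2\|\psi\|^2-\|c^*(\chi e_p)\psi\|^2.
$$
This gives \eqref{LYrem}. It also gives \eqref{number}, since there
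are at most $C(kL)^d$ momenta with $|p|^2\le2\mu$.
\end{proof}

We estimate the last term in \eqref{LYrem} by means of wave packets.
Fix $\delta=\delta(d)\in(0,1/20]$ so small that
\begin{equation}\label{delta}
\int_{\R^d}\bigl(1-(|\xi|+\delta)^2\bigr)_+d\xi>
\frac{19}{20}\int_{\R^d}(1-|\xi|^2)_+\,d\xi.
\end{equation}
Fix also $\theta\in C_0^\infty((0,1)^d)$ with $0\le\theta\le1$ and
$\int\theta^2\ge1-\delta$. For the cube $Q=x_Q+[0,\ell)^d$ and
$\xi\in(2\pi/\ell)\Z^d$ let
$$
\vphi_{Q,\xi}(x)=\ell^{-d/2}\,
\theta\Bigl(\frac{x-x_Q}\ell\Bigr)e^{i\xi\cdot x},
\qquad
\Xi_s=\{\xi\in(2\pi/\ell)\Z^d:\ |\xi|\le\sqrt s-\delta k\}.
$$

\begin{lemma}\label{l:packets}
The family $\{\vphi_{Q,\xi}\}$ is suborthonormal. More precisely,
\begin{equation}\label{Bessel}
\sum_\xi|\vphi_{Q,\xi}\rangle\langle\vphi_{Q,\xi}|\le\one_Q.
\end{equation}
If $k\ell$ is large, then
\begin{gather}
\|(1-\Pi_s)\vphi_{Q,\xi}\|^2\le Cm^{-2}
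\quad\text{for }\xi\in\Xi_s,\label{leak}\\
\tfrac{19}{20}\,\mu m\le\int_0^\mu\#\Xi_s\,ds\le2\mu m.
\label{count}
\end{gather}
\end{lemma}

\begin{proof}
Inequality \eqref{Bessel} follows from Parseval's identity in
$L^2(Q)$ and $\theta\le1$. Next, $\xi\in(2\pi/L)\Z^d$, so that
$$
\sum_p|p-\xi|^{2d}\,|(\vphi_{Q,\xi},e_p)|^2
=\ell^{-2d}\|\nabla^d\theta\|^2.
$$
If $\xi\in\Xi_s$ and $|p|^2>s$, then $|p-\xi|>\delta k$. Hence the
left-hand side of \eqref{leak} is at most
$C(k\ell)^{-2d}\le Cm^{-2}$. Finally, the integral in \eqref{count}
equals $\sum_\xi(\mu-(|\xi|+\delta k)^2)_+$. This is again a Riemann
sum, and \eqref{count} follows from \eqref{Riemann} and
\eqref{delta}.
\end{proof}

A configuration of particles has an occupation vector
$n=(n(Q))_{Q\in\cQ}\in\mathbb N_0^{\cQ}$. For
$A\subset\mathbb N_0^{\cQ}$ we denote by $\one_A$ the operator of
multiplication by the indicator of the event $n\in A$. It acts on
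each of the spaces $\mathfrak h_N$. We call $A$ \emph{decreasing} if
$n\in A$ and $0\le n'\le n$ imply $n'\in A$. Let $\iota_Q$ be the
occupation vector of a single particle in $Q$. If $A_Q$ is a set
associated with the cube $Q$, we write
$$
A_Q^\sharp=\{n:\ (n-\iota_Q)_+\in A_Q\}.
$$

\begin{lemma}\label{l:monotone}
Let $A_Q$ be decreasing, let $f$ vanish outside $Q$, and let
$f=f_1+f_2$ with arbitrary $f_1,f_2\in L^2(\T)$. Then
\begin{equation}\label{monotone}
\|c^*(f)\one_{A_Q}\psi\|\le\|c^*(f_1)\psi\|
+\|f_2\|\,\|\one_{A_Q^\sharp}\psi\|.
\end{equation}
\end{lemma}

\begin{proof}
Let $B=A_Q+\iota_Q$. The operator $c^*(f)$ adds one particle in $Q$,
so
$$
c^*(f)\one_{A_Q}\psi=\one_Bc^*(f)\psi
=\one_Bc^*(f_1)\psi+\one_Bc^*(f_2)\psi.
$$
We have $c^*(f_2)=\sum_{Q'}c^*(\one_{Q'}f_2)$, and the term with
index $Q'$ changes $n$ into $n+\iota_{Q'}$. If $n+\iota_{Q'}\in B$,
then $n+\iota_{Q'}-\iota_Q$ belongs to $A_Q$. This vector is
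non-negative and dominates $n-\iota_Q$, hence it dominates
$(n-\iota_Q)_+$. Since $A_Q$ is decreasing, $n\in A_Q^\sharp$.
Therefore
$$
\one_Bc^*(f_2)=\one_Bc^*(f_2)\one_{A_Q^\sharp}.
$$
By \eqref{CAR} the norm of $c^*(f_2)$ is at most $\|f_2\|$, and
\eqref{monotone} follows.
\end{proof}

We can now state the Li--Yau bound with the additional term that we
need. From here on $\tau=\delta m$.

\begin{proposition}\label{p:free}
Let $k\ell$ be large and let $\chi$ vanish outside the cubes of a
set $\cW\subset\cQ$. For each $Q\in\cW$ let $A_Q$ be a decreasing
set on which $n(Q)<\tau$. Then for all $\psi\in\mathfrak h_N$
\begin{multline}\label{free}
\bigl(\dG(\chi(\mu+\Delta)_+\chi)\psi,\psi\bigr)\\
\le\sum_{Q\in\cW}\Bigl(\mu m\|\psi\|^2
-\frac34\,\mu m\|\one_{A_Q}\psi\|^2
+\frac{C_1\mu}m\|\one_{A_Q^\sharp}\psi\|^2\Bigr),
\end{multline}
where $C_1=C_1(d)$.
\end{proposition}

\begin{proof}
Let $j_Q=\ell^{-d}\int_Q\chi^2\in[0,1]$ and $\psi_Q=\one_{A_Q}\psi$.
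For fixed $s$ consider the linear map
$u\mapsto c^*(\chi\Pi_su)\psi$. In view of \eqref{Bessel}, the
square of its Hilbert--Schmidt norm satisfies
\begin{equation}\label{HS}
\sum_{|p|^2\le s}\|c^*(\chi e_p)\psi\|^2\ge
\sum_{Q\in\cW}\sum_{\xi\in\Xi_s}
\|c^*(\chi\Pi_s\vphi_{Q,\xi})\psi\|^2.
\end{equation}
We apply Lemma~\ref{l:monotone} with $f=\chi\vphi_{Q,\xi}$ and
$f_1=\chi\Pi_s\vphi_{Q,\xi}$. If $0\le x\le y+z$, then
$y^2\ge(1-\delta)x^2-z^2/\delta$. Together with \eqref{leak} this
gives, for $\xi\in\Xi_s$,
\begin{equation}\label{onepacket}
\|c^*(\chi\Pi_s\vphi_{Q,\xi})\psi\|^2\ge
(1-\delta)\|c^*(\chi\vphi_{Q,\xi})\psi_Q\|^2
-Cm^{-2}\|\one_{A_Q^\sharp}\psi\|^2.
\end{equation}

We have $\|\chi\vphi_{Q,\xi}\|^2\ge j_Q-\delta$. By \eqref{Bessel}
and the assumption on $A_Q$,
$$
\sum_\xi\|c(\chi\vphi_{Q,\xi})\psi_Q\|^2\le
(\dG(\one_Q)\psi_Q,\psi_Q)\le\delta m\|\psi_Q\|^2.
$$
Hence \eqref{CAR} and \eqref{count} yield
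$$
\int_0^\mu\sum_{\xi\in\Xi_s}
\|c^*(\chi\vphi_{Q,\xi})\psi_Q\|^2ds
\ge\mu m\Bigl(\frac{19}{20}j_Q-3\delta\Bigr)\|\psi_Q\|^2
\ge\mu m\Bigl(j_Q-\frac15\Bigr)\|\psi_Q\|^2.
$$
Note that $(1-\delta)(j_Q-1/5)\ge j_Q-1/4$ and
$P\|\chi\|^2=\mu m\sum_{Q\in\cW}j_Q$. Inserting \eqref{HS} and
\eqref{onepacket} into \eqref{LYrem}, and using \eqref{count} for
the error term, we bound the left-hand side of \eqref{free} by
$$
\sum_{Q\in\cW}\Bigl(\mu m\,j_Q\bigl(\|\psi\|^2-\|\psi_Q\|^2\bigr)
+\frac{\mu m}4\|\psi_Q\|^2
+\frac{C_1\mu}m\|\one_{A_Q^\sharp}\psi\|^2\Bigr).
$$
Since $j_Q\le1$, this proves \eqref{free}.
\end{proof}

\section{Lower bound for two species}\label{S:Two}

We first choose the parameters. Placing a cube of side $2\pi/L$
around each momentum $p$ and comparing volumes, we find
\begin{equation}\label{Weyl}
\Bigl|\sqrt{\mu_j}-2\pi\Bigl(\frac j{\omega_dL^d}\Bigr)^{1/d}\Bigr|
\le\frac{\pi\sqrt d}L.
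\end{equation}
We take
$$
\mu=\mu_N,\qquad L/\ell=\lfloor2\sqrt d\,L/a\rfloor+1.
$$
Then $a/(3\sqrt d)\le\ell<a/(2\sqrt d)$ and, by \eqref{Pm},
\begin{equation}\label{E0}
E_0(N)=\mu N-PL^d=\mu N-\mu m\,\#\cQ.
\end{equation}
Since $N\ge\rho a^d$, for large $\rho a^d$ we have
\begin{equation}\label{scales}
\mu\asymp\rho^{2/d},\qquad m\asymp(k\ell)^d\asymp\rho a^d.
\end{equation}
We can therefore fix $C_d$ in \eqref{cond} so large that the results
of \S\ref{S:Free} apply and
\begin{equation}\label{param}
k\ell\ge\pi/2,\qquad m\ge\max(1,C_1),\qquad
m^2\ge8\cdot3^dC_1,\qquad v\tau\ge16\mu.
\end{equation}

Two cubes are \emph{neighbours}, $Q\sim Q'$, if their closures meet.
In particular $Q\sim Q$, and a cube has at most $3^d$ neighbours.
Chains and connected components of sets of cubes refer to this
relation. Let $n_\up$ and $n_\dn$ be the occupation vectors of $X$
and $Y$. Points of neighbouring cubes are at distance less than $a$,
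so
\begin{equation}\label{I}
\sum_{i,j}V(x_i-y_j)\ge I:=v\sum_{Q\sim Q'}n_\up(Q)\,n_\dn(Q').
\end{equation}

Let $\sigma$ be one of the spins and $\sigma'$ the other. A cube is
\emph{$\sigma$-dense} if $n_\sigma(Q)\ge\tau$, and
\emph{$\sigma$-sparse} otherwise. We split the set of
$\sigma'$-sparse cubes into components and define $\cW_\sigma$ as
the union of those components that contain a $\sigma$-particle. We
also put
$$
\cO=\cW_\up\cap\cW_\dn,\qquad
\cU_\sigma=\cW_\sigma\setminus\cO,\qquad
\cZ=\cQ\setminus(\cU_\up\cup\cU_\dn).
$$
Thus $\cU_\sigma$ is the region of the pure phase $\sigma$, while
$\cZ$ consists of $\cO$ and of the cubes that lie in neither
$\cW_\up$ nor $\cW_\dn$. All these sets depend on $(X,Y)$.

Two kinds of error will occur. Let $D_\sigma$ be the number of
$\sigma$-particles whose cube has a $\sigma'$-dense neighbour. Let
$B_\sigma$ be the number of cubes $Q\in\cW_\sigma$ that belong to
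$\cW_{\sigma'}$ either in the given configuration or after one
$\sigma$-particle has been removed from $Q$.

\begin{lemma}\label{l:errors}
For every configuration
\begin{equation}\label{errors}
D_\sigma\le\frac I{v\tau},\qquad
B_\sigma\le3^d\,\#\cO+\frac I{v\tau}.
\end{equation}
\end{lemma}

\begin{proof}
Let $\sigma=\up$. Each particle counted by $D_\up$ contributes at
least $v\tau$ to $I$, which gives the first inequality.

Let $Q$ be counted by $B_\up$ and suppose that $Q\notin\cO$. Then
the removal of an $\up$-particle from $Q$ changes $\cW_\dn$, and so
$Q$ is $\up$-dense. After the removal there is a chain
$Q=Q_0\sim Q_1\sim\dots\sim Q_r$ of distinct $\up$-sparse cubes with
a $\dn$-particle in $Q_r$. If $r=0$, then $Q$ contains a
$\dn$-particle. If $r\ge1$, then the cubes $Q_1,\dots,Q_r$ were not
affected by the removal, so $Q_1\in\cW_\dn$. In that case either
$Q_1$ is $\dn$-dense, or it is $\dn$-sparse and belongs to $\cW_\up$
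together with $Q$.

Thus every cube counted by $B_\up$ either has a neighbour in $\cO$,
or is $\up$-dense and has a neighbour containing a $\dn$-particle.
There are at most $3^d\#\cO$ cubes of the first kind and at most
$I/(v\tau)$ of the second.
\end{proof}

Let $T_\sigma(\psi)$ be the kinetic energy of the $\sigma$-particles,
and let
$$
S_\sigma=(N_\sigma-C_0m\,\#\cW_\sigma)_+.
$$

\begin{lemma}\label{l:one}
For every state $\psi$ and $\sigma=\up,\dn$
\begin{equation}\label{one}
T_\sigma(\psi)-\mu N_\sigma\ge\mu\Bigl\langle
-m\,\#\cW_\sigma+\frac34\,m\,\#\cO+S_\sigma
-3D_\sigma-\frac{C_1}mB_\sigma\Bigr\rangle.
\end{equation}
\end{lemma}

\begin{proof}
Let $\sigma=\up$. We fix a $Y$ for which
$\phi=\psi(\cdot,Y)\in H^1$, prove the inequality for $\phi$, and
then integrate over $Y$. All the auxiliary objects below depend on
$Y$ only through $n_\dn$.

\emph{Localization.} Let $t(x)$ be the minimum of $1$ and
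$\ell^{-1}$ times the distance, in the maximum norm, from $x$ to the
union of the $\dn$-dense cubes. If there are no such cubes, $t=1$.
We set $\chi=\sin(\pi t/2)$ and $\tilde\chi=\cos(\pi t/2)$. Then
$\chi=0$ on the closures of the $\dn$-dense cubes, and $\chi=1$
outside the union $\Sigma$ of their neighbours. By \eqref{param},
$$
|\nabla\chi|^2+|\nabla\tilde\chi|^2\le
\Bigl(\frac\pi{2\ell}\Bigr)^2\one_\Sigma\le\mu\one_\Sigma.
$$
Let $\cC_1,\cC_2,\dots$ be the components of the set of $\dn$-sparse
cubes, and let $\chi_i$ be equal to $\chi$ on the cubes of $\cC_i$
and to zero elsewhere. Since $\chi$ vanishes on the boundary of each
component, the $\chi_i$ are Lipschitz. Their supports are disjoint
and their sum is $\chi$.

For $q(u)=\|\nabla u\|^2-\mu\|u\|^2$ the IMS localization formula
gives
$$
q(u)=q(\chi u)+q(\tilde\chi u)
-\int(|\nabla\chi|^2+|\nabla\tilde\chi|^2)|u|^2
\ge\sum_iq(\chi_iu)-2\mu\int_\Sigma|u|^2.
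$$
We bound $-\Delta-\mu$ below by the bounded operator
$$
g=\mu(1-\Pi_{2\mu})-(\mu+\Delta)_+.
$$
Applying this in each variable of $\phi$, we obtain
\begin{equation}\label{IMS}
\|\nabla\phi\|^2-\mu N_\up\|\phi\|^2\ge
\sum_i\bigl(\dG(\chi_ig\chi_i)\phi,\phi\bigr)
-2\mu(D_\up\phi,\phi).
\end{equation}

\emph{Occupied components.} We write $\phi=\sum_\nu\phi_\nu$, where
$\nu=(\nu_i)$ and $\phi_\nu$ is the restriction of $\phi$ to the
configurations with exactly $\nu_i$ particles in $\cC_i$ for each
$i$. The operator $\dG(\chi_ig\chi_i)$ preserves $\nu$ and
annihilates $\phi_\nu$ if $\nu_i=0$. For $i\ne j$ the operator
$\dG(\chi_ig\chi_j)$ changes $\nu$, so its expectation in $\phi_\nu$
is zero. Therefore
\begin{equation}\label{sectors}
\sum_i\bigl(\dG(\chi_ig\chi_i)\phi,\phi\bigr)
=\sum_\nu\bigl(\dG(\chi^\nu g\chi^\nu)\phi_\nu,\phi_\nu\bigr),
\qquad\chi^\nu=\sum_{i:\,\nu_i\ge1}\chi_i.
\end{equation}
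For the configurations with a given $\nu$, the set $\cW_\up$ is the
fixed set $\cW=\bigcup_{\nu_i\ge1}\cC_i$, and $\chi^\nu$ vanishes
outside its cubes.

\emph{The negative part of $g$.} For $Q\in\cW$ let $A_Q$ be the set
of $n\in\mathbb N_0^{\cQ}$ for which $Q$ can be joined to a cube
containing a point of $Y$ by a chain of cubes $Q'$ with
$n(Q')<\tau$, both ends included. This set is decreasing, and
$n(Q)<\tau$ on it. Moreover, $n_\up\in A_Q$ if and only if
$Q\in\cW_\dn$. Hence the number of $Q\in\cW$ with $n_\up\in A_Q$ is
$\#\cO$, and the number of those with $n_\up\in A_Q^\sharp$ is
$B_\up$. Proposition~\ref{p:free} gives
\begin{multline}\label{negative}
\bigl(\dG(\chi^\nu(\mu+\Delta)_+\chi^\nu)\phi_\nu,\phi_\nu\bigr)\\
\le\mu\Bigl(\Bigl(m\,\#\cW_\up-\frac34\,m\,\#\cO
+\frac{C_1}mB_\up\Bigr)\phi_\nu,\phi_\nu\Bigr).
\end{multline}

\emph{The positive part of $g$.} For the configurations with the
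given $\nu$ we have $\chi^\nu(x_i)=1$ whenever $x_i\notin\Sigma$.
Thus $\sum_i\chi^\nu(x_i)^2\ge N_\up-D_\up$, and by \eqref{number}
$$
\bigl(\dG(\chi^\nu(1-\Pi_{2\mu})\chi^\nu)\phi_\nu,\phi_\nu\bigr)
\ge(N_\up-C_0m\,\#\cW)\|\phi_\nu\|^2-(D_\up\phi_\nu,\phi_\nu).
$$
The left-hand side is also non-negative, so it is at least
$((S_\up-D_\up)\phi_\nu,\phi_\nu)$. Combining this with \eqref{IMS},
\eqref{sectors} and \eqref{negative}, and integrating over $Y$, we
obtain \eqref{one}.
\end{proof}

\begin{proposition}\label{p:two}
Under the conditions \eqref{cond} every state satisfies
\begin{equation}\label{two}
\cE(\psi)-E_0(N)\ge\bigl\langle J+\mu S_\up+\mu S_\dn\bigr\rangle,
\qquad J:=\frac{\mu m}4\,\#\cZ+\frac I2.
\end{equation}
\end{proposition}

\begin{proof}
By \eqref{errors} and \eqref{param},
$$
\mu\sum_\sigma\Bigl(3D_\sigma+\frac{C_1}mB_\sigma\Bigr)
\le\frac{2\cdot3^dC_1\mu}m\,\#\cO+\frac{8\mu I}{v\tau}
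\le\frac{\mu m}4\,\#\cO+\frac I2.
$$
We also have
$\#\cW_\up+\#\cW_\dn=\#\cQ+\#\cO-\#(\cZ\setminus\cO)$. Adding the
two inequalities \eqref{one} and using \eqref{I}, we get
$$
\cE(\psi)-\mu N+\mu m\,\#\cQ\ge\Bigl\langle
\frac{\mu m}4\,\#\cO+\mu m\,\#(\cZ\setminus\cO)+\frac I2
+\mu S_\up+\mu S_\dn\Bigr\rangle.
$$
In view of \eqref{E0}, this implies \eqref{two}.
\end{proof}

\section{Ferromagnetism and phase separation}\label{S:Proofs}

It remains to estimate the right-hand side of \eqref{two} for a
single configuration. A $\sigma$-particle is called \emph{misplaced}
if its cube is not in $\cU_\sigma$. A \emph{boundary pair} is a pair
$Q\sim Q'$ with $Q\in\cU_\up$ and $Q'\notin\cU_\up$.

\begin{lemma}\label{l:geometry}
Every configuration has at most $CJ/\mu$ misplaced particles and at
most $CJ/(\mu m)$ boundary pairs.
\end{lemma}

\begin{proof}
The cube of a misplaced $\sigma$-particle lies either in $\cO$ or
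outside $\cW_\sigma$. A cube of $\cO$ contains fewer than $\delta m$
particles of each spin. A cube that contains a $\sigma$-particle and
is not in $\cW_\sigma$ must be $\sigma'$-dense. So the number of
misplaced $\sigma$-particles is at most
$\delta m\,\#\cZ+I/(v\tau)\le CJ/\mu$.

At most $3^d\#\cZ$ boundary pairs have $Q'\in\cZ$. For the others
$Q'\in\cU_\dn$. Then $Q$ is a neighbour of a cube of $\cW_\dn$ but
is not in $\cW_\dn$, so $Q$ is $\up$-dense. For the same reason $Q'$
is $\dn$-dense. Such a pair contributes at least
$v\tau^2\ge16\delta\mu m$ to $I$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:main}]
Let $N_*\ge1$. By \eqref{two} and \eqref{scales} it suffices to show
that for every configuration
\begin{equation}\label{pointwise}
J+\mu S_\up+\mu S_\dn\ge\kappa\mu
\min\bigl\{N_*,\ m^{1/d}N_*^{1-1/d}\bigr\}.
\end{equation}
This is clear if $S_\up\ge N_*/2$ or $S_\dn\ge N_*/2$. Otherwise
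$$
\#\cW_\sigma\ge w:=\frac{N_*}{2C_0m},\qquad\sigma=\up,\dn.
$$
If $\#\cZ\ge w/2$, then $J\ge\kappa\mu N_*$. If $\#\cZ<w/2$, then
both $\cU_\up$ and $\cU_\dn$ contain at least $w/2$ cubes. We apply
the relative isoperimetric inequality in $(0,L)^d$ to the union of
the cubes of $\cU_\up$. It shows that there are at least
$\kappa w^{1-1/d}$ boundary pairs. By Lemma~\ref{l:geometry},
$$
J\ge\kappa\mu m\,w^{1-1/d}\ge\kappa\mu\,m^{1/d}N_*^{1-1/d}.
$$
This proves \eqref{pointwise}, and hence \eqref{main}. For $N_*=0$
the Hamiltonian is the free one, which gives the last assertion of
the theorem.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:sep}]
In this proof the constants may also depend on $V$, $\rho_\up$ and
$\rho_\dn$. For large $L$ the conditions \eqref{cond} hold, and the
lower bound in \eqref{surface} follows from \eqref{main}.

For the upper bound let $b_\sigma=(L-2R_0)N_\sigma/N$ and
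$$
\Omega_\up=(0,L)^{d-1}\times(0,b_\up),\qquad
\Omega_\dn=(0,L)^{d-1}\times(b_\up+R_0,L-R_0).
$$
These boxes are at distance $R_0$ from each other in $\T$. We fill
the first $N_\sigma$ Dirichlet eigenfunctions of $\Omega_\sigma$
with $\sigma$-particles. The resulting state has no interaction
energy. The volume comparison that gave \eqref{Weyl} shows that the
Dirichlet eigenvalues of $\Omega_\sigma$ satisfy
$$
\sqrt{\lambda_j}\le
2\pi\Bigl(\frac j{\omega_d|\Omega_\sigma|}\Bigr)^{1/d}
+\frac{\pi\sqrt d}{b_\sigma}.
$$
Since $N_\sigma/|\Omega_\sigma|=NL^{-d}(1+O(1/L))$, summation over
$j$ and $\sigma$ gives
$$
E(N_\up,N_\dn)\le K_dN^{1+2/d}L^{-2}+O(L^{d-1}).
$$
By \eqref{Weyl},
\begin{equation}\label{E0asymp}
E_0(N)=K_dN^{1+2/d}L^{-2}+O(L^{d-1}),
\end{equation}
and \eqref{surface} and \eqref{bulk} follow.

Finally, let $x\in M_R$ with $R\ge a$, and choose one particle of
each spin within distance $R$ of $x$. If neither is misplaced, their
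cubes belong to $\cU_\up$ and $\cU_\dn$. These cubes are joined by a
chain that stays within distance $CR$ of $x$, and the chain contains
a boundary pair. So $M_R$ is covered by the balls of radius $CR$
around the misplaced particles and the boundary pairs. By
Lemma~\ref{l:geometry}, $|M_R|\le CR^dJ/\mu$, and \eqref{two} gives
$$
\langle|M_R|\rangle\le CR^d\mu^{-1}\bigl(\cE(\psi)-E_0(N)\bigr).
$$
Together with \eqref{surface} this proves \eqref{mixed}.
\end{proof}

\section{Necessity of the conditions}\label{S:Sharp}

We conclude with the step potential $V=v\one_{\{|x|<a\}}$,
$0<v\le\infty$, which describes soft and hard spheres.

\begin{proposition}\label{p:sharp}
Let $N_\up=N_\dn$, $L\to\infty$ and $N/L^d\to\rho>0$. Then
$$
\limsup L^{-d}E(N_\up,N_\dn)<K_d\,\rho^{1+2/d}
=\lim L^{-d}E_0(N)
$$
in each of the following cases:
\begin{itemize}
\item[(i)] $v\rho a^d<4(1-2^{-2/d})K_d\,\omega_d^{-1}\rho^{2/d}$;
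\item[(ii)] $d=2$ or $d=3$, and $\rho a^d$ is smaller than a
positive absolute constant.
\end{itemize}
\end{proposition}

\begin{proof}
In case (i) we use the product of two Slater determinants of plane
waves. Both densities are constant, so its energy is
$2E_0(N/2)+v\omega_da^dN^2/(4L^d)$. By \eqref{E0asymp} the energy
per unit volume tends to
$$
2^{-2/d}K_d\,\rho^{1+2/d}+\tfrac14\,v\omega_da^d\rho^2
<K_d\,\rho^{1+2/d}.
$$

In case (ii) we use the following consequence of the results of
\cite{LSS}. For $d=2,3$ consider fermions in a Dirichlet cube, with
a hard core of diameter $a$ between all pairs and with density
$\rho/2$ for each spin. Their ground state energy per unit volume in
the thermodynamic limit is
$2^{-2/d}K_d\,\rho^{1+2/d}(1+o(1))$ as $\rho a^d\to0$. A state of
this system in a cube of side $L-a$ is also a state for \eqref{H},
with zero interaction energy. This gives the required bound.
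\end{proof}

\begin{remark}
For step potentials in dimensions two and three,
Theorem~\ref{T:main} and Proposition~\ref{p:sharp} locate the
saturated phase up to constant factors. The gas is fully polarized
if $\min\{\rho a^d,\ v\rho^{1-2/d}a^d\}$ is large, and it is not if
this quantity is small.
\end{remark}

\end{document}
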